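\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\question}[1]{\begin{center}\fbox{\parbox{0.88\textwidth}{\centering #1}}\end{center}}

\title{Computing Sparse Spanning Subgraphs Locally\\ with $\wt\Theta(\sqrt m)$ Probes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finding a sparse spanning subgraph is one of the basic problems of local computation. Given probe access to a connected graph with $n$ vertices and $m$ edges, an algorithm must decide whether a queried edge belongs to one fixed connected spanning subgraph with at most $(1+\e)n$ edges. Levi, Ron and Rubinfeld [RANDOM'14] introduced the problem and showed that $\Omega(\sqrt n)$ probes are necessary. The best upper bounds have been $\wt O(n^{2/3})$ for bounded degree graphs, due to Lenzen and Levi [ICALP'18], and $\wt O(n)$ for arbitrary graphs, due to Bodwin and Fleischmann [ITCS'24].

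We determine the probe complexity up to logarithmic factors. Our main result is an algorithm that makes $\wt O(\sqrt m/\e^3)$ probes on every connected graph, and we prove an $\Omega(\sqrt m)$ lower bound that extends to dense graphs. For bounded degree graphs and constant $\e$, we show that $O(\sqrt n\log n)$ probes suffice even if the subgraph must have the optimal stretch $O(\log n)$. The algorithms use random walk collisions to access weighted dot products of spectral embeddings, as sublinear time clustering algorithms do, but need no assumption on expansion or cluster structure.
\end{abstract}

\section{Introduction}

A spanning tree is the smallest certificate that a graph is connected, and computing one is a first step in many graph algorithms. When the graph is too large to read, one would like to compute only the part of the answer that is needed. Local computation algorithms~\cite{RTVX11,ARVX12} formalize this. The algorithm is asked about one edge, makes a few probes to the input, and says whether the edge is kept. It remembers nothing between queries, yet all its answers must describe the same subgraph.

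An exact spanning tree cannot be computed this way with $o(n)$ probes, since a path and a cycle look alike around most edges. Levi, Ron and Rubinfeld~\cite{LRR20} therefore allowed $(1+\e)n$ edges. This is the \emph{local sparse spanning graph} (LSSG) problem. They proved that $\Omega(\sqrt n)$ probes are needed on graphs of constant degree. For general graphs of constant degree the best upper bound has been the $\wt O(n^{2/3})$ of Lenzen and Levi~\cite{LL18}. The bound $\wt O(\sqrt n)$ is known under assumptions such as high conductance~\cite{LMT24}. This leaves the following question.

\question{Can a sparse spanning subgraph of every connected bounded degree graph be computed locally with $\approx\sqrt n$ probes?}

Less is known when the degrees grow. The $n^{2/3}$ bounds carry a polynomial dependence on the maximum degree $\Delta$~\cite{LL18,PRVY19,ACLP23}, and for arbitrary graphs the best bound has been $\wt O(n)$~\cite{BF24}. So we also ask:

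\question{How does the probe complexity of the problem depend on the density of the graph?}

We answer both questions.

\paragraph{The case of bounded degree.}
A subgraph has \emph{stretch} $t$ if it joins the endpoints of every edge of the input by a path of length at most $t$. We match the lower bound of~\cite{LRR20} up to one logarithmic factor, and we obtain the best possible stretch at the same time.

\begin{theorem}[Informal version of Theorem~\ref{thm:stretch}]\label{thm:inf-stretch}
For constant $\Delta$ and $\e$, a subgraph with $(1+\e)n$ edges and stretch $O(\log n)$ can be computed locally with $O(\sqrt n\log n)$ probes on every connected graph of maximum degree $\Delta$.
\end{theorem}

The algorithm of~\cite{LL18} has stretch $O(\log^2 n)$ in this regime. Cubic graphs of logarithmic girth show that stretch $\Omega(\log n)$ is necessary when $\e<1/2$.

\paragraph{The case of arbitrary degrees.}
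Our main result makes no assumption on the degrees, and it is tight from sparse to dense graphs.

\begin{theorem}[Informal version of Theorems~\ref{thm:main} and~\ref{thm:lower}]\label{thm:inf-main}
A connected spanning subgraph with $(1+\e)n$ edges can be computed locally with $\wt O(\sqrt m/\e^3)$ probes on every connected graph with $m$ edges. Conversely, $\Omega(\sqrt m)$ probes are needed on $\Delta$-regular graphs for $\Delta$ ranging from $\Theta(\log n)$ to $\Theta(n)$, even if $O(n)$ edges may be kept.
\end{theorem}

For smaller degrees, the bound of~\cite{LRR20} is already within a factor $O(\sqrt{\log n})$ of $\sqrt m$.

\begin{remark}
Theorem~\ref{thm:inf-main} is in the probe model used for local spanner algorithms~\cite{PRVY19,ACLP23}, where an adjacency probe returns the position of an edge in an adjacency list. Theorem~\ref{thm:inf-stretch} uses neighbor probes only. We do not know whether $\wt O(\sqrt m)$ probes suffice for large degrees without adjacency probes, and Theorem~\ref{thm:inf-main} gives no bound on the stretch.
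\end{remark}

\begin{remark}
Both algorithms drop an edge only after finding a cycle through it, and their output is connected for every choice of the random bits. We measure the number of probes, and do not try to minimize the number of shared random bits.
\end{remark}

\noindent{\bf Related work on sparse spanning subgraphs.}
The bounds quoted above are the best ones we are aware of. The number of probes can be made independent of $n$ for minor-free graphs and other graphs that expand poorly~\cite{LRR20,LMRRS17}. At the other extreme, Levi, Medina and Tubul~\cite{LMT24} use random walks to obtain $\wt O(\sqrt n/\varphi^2)$ probes on bounded degree graphs of conductance $\varphi$. They extend this to clusterable graphs, with a cost that grows linearly in $n$ times the outer conductance. The algorithm of~\cite{LL18} is based on Voronoi partitions. It was developed into algorithms for $O(k^2)$-spanners with $\wt O(n^{1+1/k})$ edges, which make $\wt O(n^{2/3}\Delta^4)$ probes~\cite{PRVY19} and $\wt O(n^{2/3}\Delta^2)$ probes~\cite{ACLP23}. Bodwin and Fleischmann~\cite{BF24} build an oracle for a sparse spanning subgraph in $\wt O(n/\e)$ time, and show that this construction time is nearly optimal. For constant $\e$, our bound is polynomially smaller than theirs whenever $m\le n^{2-\Omega(1)}$.

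\medskip\noindent{\bf Related work on random walk collisions.}
Collisions among $\approx\sqrt n$ short walks were used by Goldreich and Ron~\cite{GR99} to test bipartiteness, and by Czumaj et al.~\cite{CGRSSS14} to find a cycle in a graph that is far from a forest. In our problem one cycle is not enough: we need a cycle through almost every superfluous edge, and these cycles must be compatible.

Collisions are also used in the work of Kapralov, Kumar, Lattanzi, Mousavifar and Wrzos-Kaminska~\cite{KKLMW22} on Dasgupta cost, which builds on~\cite{GKLMS21}. To learn how the clusters of a clusterable graph are connected, they replace the Laplacian by a spectral surrogate whose entries are weighted dot products of vertex embeddings, and they estimate these dot products from collisions. Like them, we use collisions to learn about connectivity, and weighted dot products appear in our analysis. Their surrogate is built from the bottom $k$ eigenvectors and relies on an eigenvalue gap. We use the resolvent of the Laplacian and need no gap. We also use the collision itself, since it exhibits a path.

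\medskip\noindent{\bf Related work on entropy and effective resistance.}
Several parts of the analysis adapt known arguments. Bounding the distance between walks from adjacent vertices by an entropy increment goes back to Kaimanovich and Vershik~\cite{KV83}; see also~\cite{BDKY15}. Yoshida~\cite{Yos26} recently used an entropy argument for geometrically stopped walks to test 2SAT. Our version allows arbitrary vertex weights. Comparing an unsampled edge with a sampled one is the idea behind the sampling lemma of~\cite{KKT95,Cha98} and its spectral analogue~\cite{CLMMPS15}. Determinants are used to bound online leverage scores in~\cite{CMP16}. Kosowski~\cite{Kos13} exploited the fact that walks with a uniform stationary distribution seldom revisit a vertex. The lower bound combines the hidden bridge of~\cite{LRR20}, the hidden parities of~\cite{GR02}, and edge switching as in~\cite{ER18}.

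\subsection{Basic definitions}

The input is a simple connected graph $G=(V,E)$ with $V=[n]$ and $|E|=m$. The degree of $w$ in $G$ is $d_w$. A \emph{port} is a pair $(w,i)$ with $i\le d_w$, so every edge has two ports, one at each end.

\begin{definition}[Probes]
The probe $\textsc{Degree}(w)$ returns $d_w$. The probe $\textsc{Neighbor}(w,i)$ returns the $i$-th neighbor of $w$, or $\perp$ if $i>d_w$. The probe $\textsc{Adjacency}(w,w')$ returns the index of $w'$ in the list of $w$, or $\perp$ if the two are not adjacent.
\end{definition}

\begin{definition}[Local algorithm]
A local algorithm is given $n$, its parameters, an edge $e\in E$, probe access to $G$, and a read-only random tape that is the same for all queries. It answers \emph{keep} or \emph{drop}. Its \emph{output} is the subgraph $G'$ of kept edges, which is a function of $G$ and the tape. Its \emph{probe complexity} is the largest number of probes made for one query.
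\end{definition}

For a simple graph $H$ on $V$, let $L_H$ be its (unnormalized) Laplacian. Let $R_H(u,v)$ be the effective resistance between $u$ and $v$, which is infinite if they lie in different components. We use three standard facts~\cite{LP16}. If $u$ and $v$ are connected, then $R_H(u,v)=b^TL_H^+b$ for $b=\one_u-\one_v$. Deleting edges does not decrease resistances. Adding an edge $uv$ to a connected graph $H$ multiplies its number of spanning trees by $1+R_H(u,v)$.

\begin{definition}[Resolvent embedding]\label{def:emb}
Fix $\alpha\in(0,1]$ and let $g^H=(\alpha I+L_H)^{-1}$. The embedding of a vertex $u$ is $g^H_u=g^H\one_u$. For weights $\omega:V\to(0,\infty)$, put
\[
\|f\|_\omega=\sum_w\omega(w)|f(w)|,\qquad
\langle f,f'\rangle_\omega=\sum_w\omega(w)f(w)f'(w),\qquad
\delta_{H,\omega}(u,v)=\frac{\|g^H_u-g^H_v\|_\omega}{\|g^H_u+g^H_v\|_\omega}.
\]
We omit the superscript $H$ when the graph is clear.
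\end{definition}

\section{Technical overview}

We first state the main result formally. If only a degree bound $\Delta$ is known, one can take $\bar m=n\Delta/2$.

\begin{theorem}\label{thm:main}
Let $\e\in(0,1]$, and suppose that a bound $\bar m\ge m$ is given. There is a local algorithm (\textsc{KeepEdge}; Algorithm~\ref{alg:main}) with probe complexity $O(\sqrt{\bar m}\cdot\e^{-3}\log^{7/2}n)$ whose output is always a connected spanning subgraph of $G$, and has at most $(1+\e)n$ edges with probability at least $1-n^{-2}$.
\end{theorem}

The algorithm is a local version of Kruskal's algorithm. The tape gives every port an independent uniform \emph{rank} in $[0,1]$, and the rank of an edge is the larger of the ranks of its two ports. Only the order of the ranks is used, so a random permutation of $V\times[n]$ can stand in for them. For $x\in[0,1]$, call a port \emph{$x$-active} if its rank is at most $x$. Let $a_x(w)$ be the number of $x$-active ports at $w$, and let $H_x$ be the graph of edges of rank at most $x$. An edge is dropped if random walks from its endpoints meet while using only edges of smaller rank.

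\begin{algorithm}[H]
\caption{$\textsc{KeepEdge}(G,e=uv)$ \hfill probes $\approx\sqrt m$}
\label{alg:main}
\begin{algorithmic}[1]
\STATE $\alpha\gets\e^3/(10^5\ln^2n)$, \quad $\Lambda\gets6\log_2n$, \quad $B\gets\lceil5000\sqrt{\Lambda\bar m}/\alpha\rceil$
\STATE $x\gets$ the rank of $e$
\FOR{$\lceil40\ln n\rceil$ independent trials}
\STATE \textbf{if} $\textsc{Collide}(H_x-e,a_x,u,v,B)$ \textbf{then return} drop \hfill\textit{\# See Algorithm~\ref{alg:collide}}
\ENDFOR
\STATE \textbf{return} keep
\end{algorithmic}
\end{algorithm}

No edge of the minimum spanning tree with respect to the ranks can be dropped, so the output is connected. The work lies in showing that nearly all other edges are dropped. Section~\ref{sec:close} explains why their endpoints have close embeddings in $H_x-e$. Section~\ref{sec:access} explains how close embeddings lead to a collision.

\subsection{Most edges have close endpoints, even after they are deleted}\label{sec:close}

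We begin with some properties of the embedding.

\begin{lemma}\label{lem:basic}
The matrix $g=g^H$ is symmetric and nonnegative, and its rows sum to $1/\alpha$. We have $g_u(w)>0$ exactly when $u$ and $w$ lie in the same component. Moreover, for all $u$ and $w$,
\[
g_u(w)\le g_w(w)\le\frac{2}{\alpha(1+\deg_H w)}.
\]
\end{lemma}

The vector $\alpha g_u$ is the endpoint distribution of a walk from $u$ that runs for time about $1/\alpha$. The entropy of this distribution is at most $\ln n$, and it grows whenever neighbors have different distributions. This limits the number of edges with distant endpoints, independently of $m$.

\begin{lemma}\label{lem:smooth}
For every graph $H$ on $n\ge2$ vertices and all weights $\omega$,
\[
\sum_{uv\in E(H)}\delta_{H,\omega}(u,v)^2\le2\alpha n\ln n.
\]
\end{lemma}

By itself this says nothing about cycles. The endpoints of a bridge may be close simply because walks cross the bridge. We need them to remain close when the edge is deleted. The reason for choosing the resolvent is that the effect of a deletion can be computed exactly.

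\begin{lemma}\label{lem:delete}
Let $e=uv$ be an edge of $H$, and suppose that $R_{H-e}(u,v)\le\tau<\infty$ and $\delta_{H,\omega}(u,v)\le\frac1{4(1+\tau)}$. Then $\delta_{H-e,\omega}(u,v)\le\frac13$.
\end{lemma}

\begin{proof}
Write $g=g^H$, $\bar g=g^{H-e}$, $b=\one_u-\one_v$ and $c=\one_u+\one_v$. Since $L_H=L_{H-e}+bb^T$, we have $\bar g=g+gbb^T\bar g$. Put $r=b^T\bar gb$. Then $r\le b^TL_{H-e}^+b\le\tau$, and
\[
\bar gb=(1+r)\,gb,\qquad \bar gc=gc+\bigl(\bar g_u(u)-\bar g_v(v)\bigr)\,gb.
\]
By Lemma~\ref{lem:basic}, the numbers $\bar g_u(u)-\bar g_u(v)$ and $\bar g_v(v)-\bar g_u(v)$ are nonnegative. Their sum is $r$, so $|\bar g_u(u)-\bar g_v(v)|\le r$. With $\delta=\delta_{H,\omega}(u,v)$ we obtain
\[
\delta_{H-e,\omega}(u,v)=\frac{\|\bar gb\|_\omega}{\|\bar gc\|_\omega}\le\frac{(1+r)\delta}{1-r\delta}\le\frac{1/4}{3/4}=\frac13.\qedhere
\]
\end{proof}

It remains to count the edges whose resistance is large when they arrive. Each such edge either merges two components or greatly increases the number of spanning trees. A graph with few edges cannot have many spanning trees, which gives the following bound.

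\begin{lemma}\label{lem:resist}
Let $\tau\ge6$, and let $F$ be a forest on $V$ with $c$ components. Suppose that $t$ new edges are added to $F$ one at a time, and that the resistance between the endpoints of each exceeds $\tau$ just before it is added. Then $t\le c-1+4n/\tau$.
\end{lemma}

When $F$ has no edges and $\tau=8/\e$, the bound is $n-1+\e n/2$. This is where the leading constant $1$ in Theorem~\ref{thm:main} comes from. Lemma~\ref{lem:smooth} concerns a fixed graph, while every edge is examined in its own graph $H_x$. The random order takes care of this: the most recently added edge is uniformly distributed among the edges present.

\subsection{Sublinear access to the edges of smaller rank}\label{sec:access}

\begin{definition}[Walk with blocked ports]\label{def:walk}
Let $H$ be a graph, and let $a(w)\ge\deg_Hw$ be integers. Give each vertex $w$ a total of $a(w)$ ports, of which $\deg_Hw$ lead to its neighbors in $H$ and the others are \emph{blocked}. In one \emph{step} at $w$, the walk stops with probability $\alpha/(\alpha+a(w))$. Otherwise it picks a uniform port of $w$, follows it if it is not blocked, and stays at $w$ if it is.
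\end{definition}

\begin{algorithm}[H]
\caption{$\textsc{Collide}(H,a,u,v,B)$ \hfill $2B$ steps}
\label{alg:collide}
\begin{algorithmic}[1]
\STATE Run the walk from $u$ for $B$ steps in total, starting a new walk from $u$ whenever it stops
\STATE Do the same, independently, from $v$
\STATE \textbf{return} true if some vertex was visited both from $u$ and from $v$, and false otherwise
\end{algorithmic}
\end{algorithm}

In Algorithm~\ref{alg:main} the ports of the walk are the $x$-active ones. Such a port is blocked if its edge is $e$ or if the other port of its edge is not $x$-active. A step therefore costs one probe of each type.

With $\omega=\alpha+a$, a walk from $u$ takes $\omega(w)g_u(w)$ steps at $w$ in expectation. So if a collision at $w$ is counted with weight $1/\omega(w)$, the expected count for two walks is the weighted dot product $\langle g_u,g_v\rangle_\omega$. We count collisions along whole trajectories, since endpoints alone would be too few in a dense graph. Collisions then come in clumps, but the diagonal bound in Lemma~\ref{lem:basic} keeps the clumps small.

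\begin{lemma}\label{lem:collide}
Let $\omega=\alpha+a$, let $A=\sum_wa(w)$, and let $\beta=\max_w\frac{a(w)}{1+\deg_Hw}$. Suppose that $u\ne v$, $\delta_{H,\omega}(u,v)\le1/3$ and $B\ge200\sqrt{\beta A}/\alpha$. Then $\textsc{Collide}(H,a,u,v,B)$ returns true with probability at least $1/8$.
\end{lemma}

This lemma explains why we rank ports. At threshold $x$ there are $A\approx xm$ active ports, and about an $x$ fraction of them are unblocked, so $\beta\approx1/x$. The product $\beta A$ is about $m$ at every threshold. With one rank per edge we would have to treat all $2m$ ports as active, and the product would be much larger for small thresholds.

\subsection{Logarithmic stretch, and the lower bound}

In Algorithm~\ref{alg:main}, the path that replaces a dropped edge may itself contain dropped edges. To control the stretch we run the walks in a backbone that is kept in full. It consists of a locally computable forest with large components and a sparse random sample of the other edges.

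\begin{theorem}\label{thm:stretch}
Let $\e\in(0,1]$, and suppose that $G$ has maximum degree at most a given $\Delta\ge2$. There is a local algorithm (\textsc{KeepEdgeLowStretch}; Algorithm~\ref{alg:stretch}) that makes $O(\sqrt n\log n)\cdot\poly(\Delta/\e)$ neighbor probes. Its output always has stretch $O(\Delta^4\e^{-6}\log n)$, and has at most $n-1+\e n$ edges in expectation.
\end{theorem}

The output always has at least $n-1$ edges. So after replacing $\e$ by $\e/10$, Markov's inequality bounds its size by $(1+\e)n$ with probability at least $9/10$.

For the lower bound we use about $n/\Delta$ dense blocks, joined at random by a constant number of hidden edges per vertex. Finding one hidden edge takes about $\Delta$ probes, and about $\sqrt{n/\Delta}$ hidden edges must be found before they close a cycle.

\begin{theorem}\label{thm:lower}
For every integer $C\ge1$ there are constants $c_0,c_1>0$ for which the following holds. Let $n=4k\Delta$, where $k\ge8$ and $\Delta\ge c_0\ln n$ are integers. Suppose that on every connected $\Delta$-regular graph with $n$ vertices, a local algorithm outputs a connected spanning subgraph with at most $Cn$ edges with probability at least $2/3$. Then its probe complexity is at least $c_1\sqrt{n\Delta}$.
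\end{theorem}

Appendix~\ref{app:main} contains the remaining proofs for Theorem~\ref{thm:main}. Appendices~\ref{app:stretch} and~\ref{app:lower} prove Theorems~\ref{thm:stretch} and~\ref{thm:lower}.

\appendix

\section{Proof of main result (Theorem~\ref{thm:main})}\label{app:main}

We prove the lemmas of the overview in order, add a lemma on the number of active ports, and then combine them.

\subsection{Properties of the embedding (Proofs of Lemmas~\ref{lem:basic} and~\ref{lem:smooth})}

Row $u$ of the identity $(\alpha I+L_H)g=I$ reads
\begin{equation}\label{eq:row}
(\alpha+\deg_Hu)\,g_u=\one_u+\sum_{v\sim u}g_v,
\end{equation}
where $v\sim u$ denotes adjacency in $H$. We also record the relation to the walk of Definition~\ref{def:walk}. Let $\omega=\alpha+a$ and $D=\mathrm{diag}(\omega)$. The substochastic transition matrix of the walk is $Q=I-D^{-1}(\alpha I+L_H)$, so $\sum_{t\ge0}Q^t=gD$. Hence the number $N(w)$ of steps taken at $w$ by one walk from $u$ satisfies
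\begin{equation}\label{eq:visits}
\E_u[N(w)]=\omega(w)\,g_u(w).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
Symmetry is clear, and $L_H\one=0$ gives the row sums. Nonnegativity and the description of the support follow from~\eqref{eq:visits} with $a=\deg_H$.

Let $f=g_w$, so that $(\alpha I+L_H)f=\one_w$. At a vertex $z\ne w$ we have $(\alpha+\deg_Hz)f(z)=\sum_{z'\sim z}f(z')$, which forces $f(z)<\max f$. Thus the maximum is at $w$, and $g_u(w)=f(u)\le f(w)$.

For real $y$ we have $\alpha y^2+(f(w)-y)^2\ge\frac{\alpha}{1+\alpha}f(w)^2\ge\frac\alpha2f(w)^2$. Since $H$ is simple,
\[
f(w)=f^T(\alpha I+L_H)f\ge\alpha f(w)^2+\sum_{z\sim w}\Bigl(\alpha f(z)^2+(f(w)-f(z))^2\Bigr)\ge\frac\alpha2(1+\deg_Hw)f(w)^2.
\]
Dividing by $f(w)$ proves the last bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $h_u=\|g_u\|_\omega$, and define the probability distribution $\pi_u(w)=\omega(w)g_u(w)/h_u$. We show that both $h$ and $\pi$ change little along most edges. Multiplying~\eqref{eq:row} by $\omega/h_u$ coordinatewise gives
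\begin{equation}\label{eq:mix}
(\alpha+\deg_Hu)\,\pi_u=\frac{\omega(u)}{h_u}\one_u+\sum_{v\sim u}\frac{h_v}{h_u}\pi_v.
\end{equation}

\paragraph{Step 1: the norms.}
Summing the coordinates of~\eqref{eq:mix}, we get
\begin{equation}\label{eq:super}
\sum_{v\sim u}\Bigl(\frac{h_v}{h_u}-1\Bigr)\le\alpha\qquad\text{for every }u.
\end{equation}
Summing this over $u$ yields
\begin{equation}\label{eq:norms}
\sum_{uv\in E(H)}\frac{(h_u-h_v)^2}{h_uh_v}\le\alpha n.
\end{equation}

\paragraph{Step 2: the distributions.}
Let $\Ent$ and $\KL$ denote entropy and relative entropy in nats. Adjacent vertices have distributions with the same support. On that support, take the inner product of~\eqref{eq:mix} with the nonnegative vector $\ln(1/\pi_u)$, and discard the first term on the right:
\[
(\alpha+\deg_Hu)\,\Ent(\pi_u)\ge\sum_{v\sim u}\frac{h_v}{h_u}\Bigl(\Ent(\pi_v)+\KL(\pi_v\|\pi_u)\Bigr).
\]
Summing over $u$ and collecting the coefficient of each entropy gives
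\[
\sum_u\sum_{v\sim u}\frac{h_v}{h_u}\KL(\pi_v\|\pi_u)\le\sum_v\Ent(\pi_v)\Bigl(\alpha+\sum_{u\sim v}\Bigl(1-\frac{h_v}{h_u}\Bigr)\Bigr)\le2\alpha n\ln n.
\]
The last step uses $0\le\Ent(\pi_v)\le\ln n$, the inequality $1-\frac{h_v}{h_u}\le\frac{h_u}{h_v}-1$, and~\eqref{eq:super} at $v$. By Pinsker's inequality, both relative entropies of an edge $uv$ are at least $\frac12\|\pi_u-\pi_v\|_1^2$. Their coefficients sum to at least $2$. Therefore
\begin{equation}\label{eq:dists}
\sum_{uv\in E(H)}\|\pi_u-\pi_v\|_1^2\le2\alpha n\ln n.
\end{equation}

\paragraph{Combining the two bounds.}
We have
\[
\|g_u-g_v\|_\omega=\|h_u\pi_u-h_v\pi_v\|_1\le|h_u-h_v|+\min(h_u,h_v)\,\|\pi_u-\pi_v\|_1,
\]
while $\|g_u+g_v\|_\omega=h_u+h_v\ge2\sqrt{h_uh_v}$. Hence
\[
\delta_{H,\omega}(u,v)^2\le\frac12\cdot\frac{(h_u-h_v)^2}{h_uh_v}+\frac12\|\pi_u-\pi_v\|_1^2.
\]
By~\eqref{eq:norms} and~\eqref{eq:dists}, the sum over all edges is at most $\alpha n/2+\alpha n\ln n\le2\alpha n\ln n$.
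\end{proof}

\subsection{Counting edges of large resistance (Proof of Lemma~\ref{lem:resist})}

\begin{proof}
Consider the number of maximal spanning forests of the current graph, that is, the product of the spanning tree counts of its components. It starts at $1$. An edge between two components leaves it unchanged, and there are at most $c-1$ such edges. Each of the other $y$ edges multiplies it by more than $1+\tau$.

Suppose $y\ge1$. The final graph has at most $n-1+y$ edges, and each of its maximal spanning forests omits exactly $y$ of them. Therefore
\[
(1+\tau)^y\le\binom{n+y}{y}\le\Bigl(\frac{\mathrm e(n+y)}{y}\Bigr)^y.
\]
This gives $y\le\mathrm en/(1+\tau-\mathrm e)$, which is at most $4n/\tau$ because $\tau\ge6$.
\end{proof}

\subsection{Correctness of \textsc{Collide} (Proof of Lemma~\ref{lem:collide})}

\begin{proof}
Let $\mu$ be the coordinatewise minimum of $g_u$ and $g_v$, and let $h=\|g_u\|_\omega+\|g_v\|_\omega$. Then
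\begin{equation}\label{eq:overlap}
\|\mu\|_\omega=\tfrac12\bigl(h-\|g_u-g_v\|_\omega\bigr)\ge h/3.
\end{equation}
In particular, $u$ and $v$ lie in one component $U$ of $H$. All sums below range over $U$. Every vertex of $U$ has a neighbor, so $\omega\le2a$ on $U$. Put
\[
\Omega=\sum_w\omega(w),\qquad \kappa=\max_{w\in U}\langle g_w,g_w\rangle_\omega,\qquad \Gamma=\langle\mu,\mu\rangle_\omega.
\]
We have $\Omega\le2A$. By Lemma~\ref{lem:basic}, $\omega(w')g_w(w')\le4\beta/\alpha$ and $\sum_{w'}g_w(w')=1/\alpha$, so $\kappa\le4\beta/\alpha^2$. Thus $B\ge64\sqrt{\kappa\Omega}$. By Cauchy--Schwarz and~\eqref{eq:overlap}, we also have $h\le2\sqrt{\kappa\Omega}$ and $\Gamma\ge h^2/(9\Omega)$.

Think of each side as running an infinite sequence of independent walks, of which the algorithm sees the first $B$ steps. Consider the first $k=\lceil6\sqrt{\kappa\Omega}/h\rceil$ walks on each side, and note that $k^2\Gamma\ge4\kappa$.

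\paragraph{Step 1: these walks fit in the budget.}
By~\eqref{eq:visits}, their expected total number of steps is $kh\le8\sqrt{\kappa\Omega}$. So with probability at least $7/8$ they take at most $B$ steps together.

\paragraph{Step 2: these walks meet.}
For a single walk from $u$, split the pairs of steps at $w$ and $w'$ according to which comes first. The Markov property and~\eqref{eq:visits} give
\begin{equation}\label{eq:pair}
\E_u[N(w)N(w')]\le\omega(w)\omega(w')\,g_w(w')\bigl(g_u(w)+g_u(w')\bigr).
\end{equation}
Let $Y(w)$ be the number of steps at $w$ in the $k$ walks from $u$, multiplied by $\mu(w)/g_u(w)$. Define $Y'(w)$ in the same way for $v$. Then $\E Y(w)=k\,\omega(w)\mu(w)$. Since $\mu\le g_u$, inequality~\eqref{eq:pair} and independence of the walks imply
\[
\E[Y(w)Y(w')]\le\omega(w)\omega(w')\,K(w,w'),
\]
where
\[
K(w,w')=k^2\mu(w)\mu(w')+k\,g_w(w')\mu(w)+k\,g_w(w')\mu(w').
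\]
The same two statements hold for $Y'$. Let $Z=\sum_wY(w)Y'(w)/\omega(w)$. The two sides are independent, so
\[
\E Z=k^2\Gamma,\qquad \E Z^2\le\sum_{w,w'}\omega(w)\omega(w')K(w,w')^2.
\]
In the Euclidean norm with weights $\omega(w)\omega(w')$, the first term of $K$ has norm $k^2\Gamma$. Each of the other two has norm at most $k\sqrt{\kappa\Gamma}$. By the triangle inequality,
\[
\sqrt{\E Z^2}\le k^2\Gamma+2k\sqrt{\kappa\Gamma}\le2k^2\Gamma.
\]
Hence $\Pr[Z>0]\ge(\E Z)^2/\E Z^2\ge1/4$. If $Z>0$, some vertex is visited from both sides.

The events of the two steps hold together with probability at least $1/4-1/8=1/8$.
\end{proof}

\subsection{Bounding the number of active ports}

Let $A_x=\sum_wa_x(w)$, and recall that $\Lambda=6\log_2n$.

\begin{lemma}\label{lem:ports}
Let $n$ be sufficiently large. With probability at least $1-n^{-3}$, for all $x\in[0,1]$ and all $w\in V$,
\[
A_x\cdot\frac{a_x(w)}{1+\deg_{H_x}w}\le300\Lambda m.
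\]
\end{lemma}

\begin{proof}
A binomial variable $X$ with mean $\nu$ satisfies $\E2^X\le\mathrm e^\nu$ and $\E2^{-X}\le\mathrm e^{-\nu/2}$. So each of the events $X>2\nu+\Lambda$ and $X<\nu/2-\Lambda$ has probability at most $2^{-\Lambda}=n^{-6}$. For fixed $y$, the variables $A_y$, $a_y(w)$ and $\deg_{H_y}w$ are binomial, with means $2my$, $d_wy$ and $d_wy^2$. Take a union bound over all $w$ and all powers of two $y\in[1/(2m),1]$. With probability at least $1-n^{-3}$, all of them satisfy
\[
A_y\le4my+\Lambda,\qquad a_y(w)\le2d_wy+\Lambda,\qquad \deg_{H_y}w\ge d_wy^2/2-\Lambda.
\]

Suppose that $x\ge\Lambda/m$. Rounding $x$ up or down to a power of two, we get
\[
A_x\le9mx,\qquad a_x(w)\le4d_wx+\Lambda,\qquad d_wx^2\le8(\deg_{H_x}w+\Lambda).
\]
The last two bounds give $x\,a_x(w)\le33\Lambda(1+\deg_{H_x}w)$, and the claim follows from the first.

Suppose that $x<\Lambda/m$. Since $\Lambda\le n-1\le m$, we have $a_x(w)\le A_x\le A_{\Lambda/m}\le9\Lambda$. The product is then at most $81\Lambda^2\le81\Lambda m$.
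\end{proof}

\subsection{Correctness of \textsc{KeepEdge} (Proof of Theorem~\ref{thm:main})}

\begin{proof}
If $n$ is below an absolute constant, or if $\e<n^{-1/2}$, the probe bound allows us to read $G$ and output a fixed spanning tree. Assume that neither holds. The walks for a query $e$ use a part of the tape reserved for $e$, independent of the ranks.

\paragraph{Connectivity.}
The endpoints of a dropped edge are joined by a path of edges of smaller rank. By induction on the rank, the endpoints of every edge are connected in $G'$.

\paragraph{Size.}
Let $\tau=8/\e$ and $\eta=\e/36$, so that $\eta\le\frac1{4(1+\tau)}$. Let $\omega_x=\alpha+a_x$. Call an edge $e=uv$ of rank $x$
\begin{itemize}
\item \emph{resistant} if $R_{H_x-e}(u,v)>\tau$;
\item \emph{rough} if $\delta_{H_x,\omega_x}(u,v)>\eta$;
\item \emph{good} if it is neither.
\end{itemize}

Insert the resistant edges into the empty graph in order of rank. When $e$ is inserted, the current graph is a subgraph of $H_x-e$, so the resistance between the endpoints of $e$ exceeds $\tau$. By Lemma~\ref{lem:resist} there are at most $n-1+\e n/2$ resistant edges.

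To count rough edges, let $P_j$ be the set of the $j$ ports of smallest rank. Declaring these ports active determines a graph and a weight function. By Lemma~\ref{lem:smooth}, at most $b=2\alpha n\ln n/\eta^2$ edges of that graph have $\delta>\eta$. Let $I_j$ indicate that the port in $P_j\setminus P_{j-1}$ belongs to one of these edges. The number of rough edges is exactly $\sum_jI_j$.

Reveal the sets in the order $P_{2m},P_{2m-1},\dots$. Given $P_{2m},\dots,P_j$, the port that is removed next is uniform in $P_j$. So $I_j=1$ with conditional probability at most $\min(1,2b/j)$. It follows that $\sum_jI_j$ is stochastically dominated by a sum of independent Bernoulli variables with mean at most
\[
2b\,(1+\ln2m)\le8b\ln n=\frac{16\cdot36^2}{10^5}\,\e n\le\frac{\e n}4.
\]
By the Chernoff bound, there are at most $\e n/2$ rough edges, except with probability $\exp(-\e n/12)\le\exp(-\sqrt n/12)$.

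Finally, fix ranks for which the conclusion of Lemma~\ref{lem:ports} holds, and let $e=uv$ be a good edge of rank $x$. Lemma~\ref{lem:delete} gives $\delta_{H_x-e,\omega_x}(u,v)\le1/3$. Deleting $e$ reduces $1+\deg w$ by at most a factor of two, so in Lemma~\ref{lem:collide} we have $\beta A\le600\Lambda m$. Since $200\sqrt{600}<5000$, the budget $B$ is large enough. Thus $e$ is kept with probability at most $(7/8)^{40\ln n}\le n^{-5}$, and all good edges are dropped except with probability $n^{-3}$.

Altogether, $G'$ has at most $n-1+\e n$ edges except with probability $2n^{-3}+\exp(-\sqrt n/12)\le n^{-2}$.

\paragraph{Probe complexity.}
Two adjacency probes give the rank of $e$. For a step at $w$, a degree probe and the tape determine the active ports. A neighbor probe follows the chosen port, and an adjacency probe identifies the port at the other end. There are $O(B\log n)=O(\sqrt{\bar m}\cdot\e^{-3}\log^{7/2}n)$ steps in total.
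\end{proof}

\section{Logarithmic stretch (Proof of Theorem~\ref{thm:stretch})}\label{app:stretch}

In this section the parameters are
\[
p=\frac{\e}{2\Delta},\qquad \tau=\Bigl\lceil\frac{40}{p\e}\Bigr\rceil,\qquad \eta=\frac1{4(1+\tau)},\qquad \alpha=\frac{p\e\eta^2}{16\ln n},\qquad \ell=\Bigl\lceil\frac{3(\alpha+\Delta)}{\alpha}\Bigr\rceil.
\]
Note that $\ell=O(\Delta^4\e^{-6}\log n)$. We use the walk with $a\equiv\Delta$. Its weights $\omega$ are constant, and we omit them from the notation.

\subsection{The backbone}

We truncate Kruskal's algorithm, in the spirit of~\cite{LRR20,LMRRS17}. Order the edges lexicographically. Put $e$ in $F$ if, in the graph of the edges preceding $e$, one endpoint of $e$ lies in a component that has fewer than $\tau$ vertices and does not contain the other endpoint.

\begin{lemma}\label{lem:forest}
The graph $F$ is a forest with at most $1+n/\tau$ components. Membership in $F$ can be decided with $O(\tau\Delta)$ neighbor probes.
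\end{lemma}

\begin{proof}
The last edge of any cycle is not in $F$, so $F$ is a forest. Suppose that a component $U\ne V$ of $F$ has fewer than $\tau$ vertices, and let $e$ be the first edge of $G$ that leaves $U$. Among the edges preceding $e$, the component of the endpoint in $U$ is contained in $U$. So $e\in F$, a contradiction. To decide membership, search from each endpoint along preceding edges, stopping once $\tau$ vertices have been found.
\end{proof}

Let $S$ contain each edge of $E\setminus F$ independently with probability $p$, as determined by the tape. The \emph{backbone} is $H=F\cup S$.

\begin{algorithm}[H]
\caption{$\textsc{KeepEdgeLowStretch}(G,e=uv)$ \hfill probes $\approx\sqrt n$}
\label{alg:stretch}
\begin{algorithmic}[1]
\STATE \textbf{if} $e\in H$ \textbf{then return} keep
\FOR{$\lceil4\ln(2\Delta/\e)\rceil$ independent trials}
\STATE Run $k=\lceil2\sqrt n\rceil$ walks in $H$ from $u$ and $k$ walks from $v$, abandoning every walk that has not stopped within $\ell$ steps
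\STATE \textbf{if} a walk from $u$ and a walk from $v$ stop at the same vertex \textbf{then return} drop
\ENDFOR
\STATE \textbf{return} keep
\end{algorithmic}
\end{algorithm}

\subsection{Correctness of \textsc{KeepEdgeLowStretch}}

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
All of $H$ is kept, and the endpoints of a dropped edge are joined in $H$ by a path of length at most $2\ell$. This proves the stretch bound. A step takes one neighbor probe and one membership test for $F$. The probe complexity is therefore $O(k\ell\tau\Delta\log(2\Delta/\e))=O(\sqrt n\log n)\cdot\poly(\Delta/\e)$. It remains to bound the size.

\paragraph{Step 1: few edges are bad.}
For $e=uv\in E\setminus F$, write $H+e$ and $H-e$ for the backbone with and without $e$. Call $e$ \emph{bad} if $R_{H-e}(u,v)>\tau$ or $\delta_{H+e}(u,v)>\eta$. This event is independent of whether $e\in S$. So the expected number of bad edges is $1/p$ times the expected number of bad edges in $S$.

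Add to $F$, in any order, the edges of $S$ that meet the first condition. Each is added to a subgraph of $H-e$, so Lemmas~\ref{lem:resist} and~\ref{lem:forest} bound their number by $5n/\tau\le p\e n/8$. For $e\in S$ we have $H+e=H$. By Lemma~\ref{lem:smooth}, at most $2\alpha n\ln n/\eta^2=p\e n/8$ edges of $S$ meet the second condition. Hence there are at most $\e n/4$ bad edges in expectation.

\paragraph{Step 2: the other edges are likely to be dropped.}
Fix $H$, and let $e=uv\notin H$ be an edge that is not bad. Lemma~\ref{lem:delete} gives $\delta_H(u,v)\le1/3$. By~\eqref{eq:visits}, the vertex at which a walk from $u$ stops has distribution $\alpha g_u$. The coordinatewise minimum of $\alpha g_u$ and $\alpha g_v$ has mass at least $2/3$.

A walk is abandoned with probability at most $\mathrm e^{-3}<1/12$. Let $q_u(w)$ and $q_v(w)$ be the probabilities of stopping at $w$ without being abandoned, and let $\mu=\min(q_u,q_v)$. Then $\mu$ has mass at least $1/2$, so $\Gamma=\sum_w\mu(w)^2\ge1/(4n)$.

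On the support of $\mu$, let $Y(w)$ be the number of walks from $u$ in one trial that stop at $w$, multiplied by $\mu(w)/q_u(w)$. Define $Y'$ likewise for $v$. Then
\[
\E Y(w)=k\mu(w),\qquad \E[Y(w)Y(w')]\le k^2\mu(w)\mu(w')+k\mu(w)\one[w=w'],
\]
and the same holds for $Y'$. For $Z=\sum_wY(w)Y'(w)$, the calculation in the proof of Lemma~\ref{lem:collide} gives
\[
\E Z=k^2\Gamma,\qquad \sqrt{\E Z^2}\le k^2\Gamma+k\sqrt\Gamma\le2k^2\Gamma.
\]
A trial thus succeeds with probability at least $1/4$, and $e$ is kept with probability at most $\e/(2\Delta)$.

\paragraph{Step 3: the total.}
We have $m\le\Delta n/2$. The forest has at most $n-1$ edges. The sample $S$, the bad edges, and the other kept edges each contribute at most $\e n/4$ in expectation.
\end{proof}

\section{Lower bound on the number of probes (Proof of Theorem~\ref{thm:lower})}\label{app:lower}

Let $c=12800\,C$, $c_0=4c$ and $M=2\lceil k\Delta/(2c)\rceil$. Then $4k\le k\Delta/c\le M\le2k\Delta/c$.

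\subsection{The two distributions}

There are $2k$ \emph{blocks} $(a,\sigma)\in[k]\times\{\pm1\}$. A block $X$ has vertices $X^L_1,\dots,X^L_\Delta$ and $X^R_1,\dots,X^R_\Delta$. For each \emph{slot} $(i,j)\in[\Delta]^2$ we will choose an involution $\pi_{ij}$ of the blocks. If $Y=\pi_{ij}(X)$, we join $X^L_i$ to $Y^R_j$, using port $j$ at the former and port $i$ at the latter. The graph is simple and $\Delta$-regular, and every probe can be answered by evaluating one involution at one block.

If $i=1$ or $j=1$, let $\pi_{ij}$ be the identity. This makes each block connected. For each of the other $(\Delta-1)^2$ slots, draw an independent uniform perfect matching of $[M]$. A matched pair $\{a,b\}\subseteq[k]$ is a \emph{link}, and it will get a sign $z\in\{\pm1\}$. The involution of its slot exchanges $(a,\sigma)$ with $(b,z\sigma)$ for both values of $\sigma$. Blocks that lie on no link of the slot are fixed. Each link creates four edges between blocks, and different links create different edges. The expected number of links is
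\begin{equation}\label{eq:links}
\bar X=\frac{(\Delta-1)^2}{M-1}\binom k2\ge\frac{ck\Delta}{32}=100\,Cn.
\end{equation}

Now choose a uniform \emph{potential link} $\lambda$, that is, one of the $(\Delta-1)^2$ slots together with a pair in $[k]$. Condition the matchings on $\lambda$ being a link. We consider two ways of choosing the signs.
\begin{itemize}
\item In $\mathcal D_1$, all signs are independent and uniform.
\item In $\mathcal D_0$, draw a uniform $y\in\{\pm1\}^k$. Every link $\{a,b\}$ gets the sign $y_ay_b$, except that $\lambda$ gets the opposite sign.
\end{itemize}
Run the local algorithm on the four edges of $\lambda$, and let $\mathcal K$ be the event that it keeps at least one of them.

\begin{lemma}\label{lem:gap}
An algorithm with the guarantee of Theorem~\ref{thm:lower} has $\Pr_{\mathcal D_0}[\mathcal K]>0.65$ and $\Pr_{\mathcal D_1}[\mathcal K]<0.38$.
\end{lemma}

\begin{proof}
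Split the random slots other than that of $\lambda$ into two groups of at least $\Delta^2/8$ slots each. We first show that the links of each group are likely to connect $[k]$. Fix $U\subseteq[k]$ with $1\le|U|\le k/2$. In one slot, reveal the partners of the elements of $U$ one at a time. This takes at least $|U|/2$ draws. Until a link leaves $U$, each draw lands in $[k]\setminus U$ with probability at least $k/(2M)\ge c/(4\Delta)$. So no link of the group leaves $U$ with probability at most $\exp(-c\Delta|U|/64)\le n^{-200|U|}$. By a union bound, both groups connect $[k]$ with probability at least $0.98$.

Suppose that they do. In $\mathcal D_0$, every link other than $\lambda$ preserves the value $\sigma y_a$ of a block $(a,\sigma)$, and $\lambda$ reverses it. So the graph is connected, and the four edges of $\lambda$ form a cut. A connected output must contain one of them. Hence $\Pr_{\mathcal D_0}[\mathcal K]\ge0.98\cdot\frac23>0.65$.

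In $\mathcal D_1$, a spanning tree of links from the first group joins the blocks into two connected halves. Each link of the second group joins these halves independently with probability $1/2$, and there are at least $k-1\ge7$ such links. So the graph is disconnected with probability less than $0.03$ overall. The probability that it is connected and the output has more than $Cn$ edges is at most $1/3$.

Finally, consider the experiment with independent signs and no conditioning. Let $W$ be the number of links with a kept edge if the output has at most $Cn$ edges, and let $W=0$ otherwise. Then $W\le Cn$. All potential links are equally likely to be links. Therefore the probability under $\mathcal D_1$ that $\mathcal K$ occurs and the output has at most $Cn$ edges equals $\E W/\bar X$. By~\eqref{eq:links} this is at most $0.01$. In total, $\Pr_{\mathcal D_1}[\mathcal K]\le0.03+\frac13+0.01<0.38$.
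\end{proof}

\subsection{Indistinguishability}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q$ be the probe complexity. The event $\mathcal K$ is decided by $Q=4q$ probes. Suppose that $Q\le M/(100\sqrt k)$. We reveal $\lambda$ and its sign at the start, and we make the probes stronger. A probe now names a random slot and an element $a\in[k]$. It returns the partner of $a$ in the matching, and also the sign if the pair is a link. One such probe determines the answer to an original probe.

As long as the revealed links form a forest on $[k]$, their signs are independent and uniform under both distributions. Here two parallel links count as a cycle. The matchings have the same law in both cases. So the two executions can be coupled to agree until a revealed link closes a cycle.

Consider a probe whose answer is not yet known. At most $k-1$ pairs of its slot have been revealed, so the partner is uniform over at least $M-2k\ge M/2$ elements. The probe reveals a link with probability at most $2k/M$. Hence the expected number of revealed links is at most $1+2kQ/M$ at all times.

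A probe closes a cycle only if the partner is an endpoint of a link revealed earlier. If $t$ links have been revealed, this has conditional probability at most $4t/M$. So the probability that a cycle is ever closed is at most
\[
\frac{4Q}{M}\Bigl(1+\frac{2kQ}{M}\Bigr)\le\frac{4}{100\sqrt k}+\frac8{10^4}<0.05.
\]
It follows that $|\Pr_{\mathcal D_0}[\mathcal K]-\Pr_{\mathcal D_1}[\mathcal K]|<0.05$, which contradicts Lemma~\ref{lem:gap}. Therefore
\[
q>\frac{M}{400\sqrt k}\ge\frac{\Delta\sqrt k}{400\,c}=\frac{\sqrt{n\Delta}}{800\,c}.\qedhere
\]
\end{proof}

\end{document}
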